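\documentclass[11pt,reqno,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\mA}{\mathcal A}
\newcommand{\mC}{\mathcal C}
\newcommand{\mD}{\mathcal D}
\newcommand{\mF}{\mathcal F}
\newcommand{\mK}{\mathcal K}
\newcommand{\mL}{\mathcal L}
\newcommand{\mM}{\mathcal M}
\newcommand{\mN}{\mathcal N}
\newcommand{\mP}{\mathcal P}
\newcommand{\mR}{\mathcal R}
\newcommand{\fG}{\mathbf G}
\newcommand{\fL}{\mathbf L}
\newcommand{\bg}{\mathbf g}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
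\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title{Exact controllability of three-dimensional water waves\\ without the geometric control condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}
\textbf{Abstract.}
We prove that three-dimensional, doubly periodic gravity-capillary water waves are locally exactly controllable around rest, in any time, by a small pressure supported in an arbitrary nonempty open set, with no loss of Sobolev regularity. This removes the geometric control condition from a theorem of Zhu. The result is an effect of the quasi-linear terms: for the equation linearized at rest it is false, even for smooth data. We construct arbitrarily small controlled solutions that start from rest, return exactly to rest, and in between deflect every geodesic of the free surface into the control region. Then we control the linearized equation near such a solution and apply a Nash-Moser-H\"ormander theorem.
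\emph{MSC2020:} 93B05, 35Q93, 76B15, 76B45.
\end{small}

\bigskip

\emph{Contents.}
\ref{sec:intro} Introduction ---
\ref{sec:lin} The linearized operator ---
\ref{sec:geo} Geometric control on almost flat surfaces ---
\ref{sec:ret} Return to rest ---
\ref{sec:con} Controllability ---
\ref{sec:proof} Proofs ---
\ref{sec:WP} Appendix A. Well-posedness of linear operators ---
\ref{sec:NM} Appendix B. Nash-Moser theorem ---
\ref{sec:tame} Appendix C. Tame estimates.

\section{Introduction}\label{sec:intro}

How do the nonlinear terms of highest order affect the controllability of a dispersive PDE? The usual answer is a persistence theorem: the equation linearized at zero is controllable, and one shows that the quasi-linear terms do not spoil this property for small data. We prove here that, for three-dimensional water waves, these terms produce a controllability that the linearized equation does not have.

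We consider an incompressible, irrotational fluid in the region $\{-h<y<\eta(t,x)\}$, where $x\in\T^2:=(\R/2\pi\Z)^2$, with depth $h\in(0,\infty]$, gravity $g\ge0$, and surface tension normalized to $1$. Let $\psi$ be the trace of the velocity potential on the free surface and $J:=(1+|\nabla\eta|^2)^{1/2}$. The equations are
\begin{equation}\label{WW}
\begin{cases}
\pa_t\eta=G(\eta)\psi,\\[2pt]
\pa_t\psi=-g\eta+\dv\dfrac{\nabla\eta}{J}-\dfrac{|\nabla\psi|^2}2
+\dfrac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2J^2}+P.
\end{cases}
\end{equation}
Here $G(\eta)\psi$ is $J$ times the outer normal derivative of the harmonic extension of $\psi$, with Neumann condition at the bottom (decaying gradient if $h=\infty$). The control is the exterior pressure $P$, which must be supported in a given open set $\om\subset\T^2$.

\medskip

Persistence of exact controllability under quasi-linear perturbations was proved for KdV by Baldi, Floridia and Haus \cite{BFH}, and for the Schr\"odinger equation on the circle by Baldi, Haus and Montalto \cite{BHM}, by the Nash-Moser method (see also \cite{BH}). Alazard, Baldi and Han-Kwan \cite{ABH} proved it for two-dimensional gravity-capillary waves, by para-differential calculus. Recent extensions treat variable bottoms and constant vorticity (Haus and Pasquali \cite{HP}) and hydroelastic waves (Wan and Yang \cite{WY}); for stabilization see \cite{Al,DZ}. In all these works $x$ is one-dimensional, so that every ray crosses the control region.

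With several space variables this is no longer true. Zhu \cite{Zhu} proved the local exact controllability of \eqref{WW}, in any dimension, under the \emph{geometric control condition} of Bardos, Lebeau and Rauch \cite{BLR}: every straight line of the torus enters $\om$. Iandoli and Niu \cite{IN} use the same assumption for quasi-linear Schr\"odinger equations. It excludes the simplest control region, a small disc. The linear Schr\"odinger equation on $\T^2$ does not need it (Jaffard \cite{Ja}), but the dispersion of capillary waves, of order $3/2$, is weaker. In fact Zhu shows, in infinite depth, that the condition is necessary for the linearization of \eqref{WW} at rest, and for this reason he regards it as natural for the nonlinear system. We prove that the nonlinear system does not need it.

\subsection{Main result}

We write \eqref{WW} as
\begin{equation}\label{eq}
\pa_tU=\mF(U)+(0,P),\qquad U=(\eta,\psi),\qquad \mF(U)=\mL U+\mN(U),
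\end{equation}
where $\mL U:=(G(0)\psi,-(g-\Delta)\eta)$ and $\mN$ is at least quadratic.

\medskip

\emph{Notations.} Let $H^s:=H^s(\T^2,\R)$, and let $\la\cdot,\cdot\ra$ be the scalar product of $L^2$. We denote by $\|\cdot\|_s$ the norm of
\[
X^s:=H^{s+1}\times H^{s+\frac12},
\]
and by $X^s_0$ the subspace where the first component has zero mean; the mean of $\eta$ is conserved. For functions of $t\in[0,T]$ we set
\[
|U|_s:=\sup_t\|U(t)\|_s+\|\pa_tU\|_{L^2([0,T],X^{s-2})}.
\]
The projection on the frequencies $|k|\le K$ is $\Pi_K$, so that $\Pi_0$ is the mean. Constants, including those implicit in $\lesssim$, may depend on $g,h,T,\om$ and on the Sobolev indices.

\begin{theorem}[Exact controllability]\label{thm:1}
There is a universal constant $s_0$ with the following property. Let $T>0$, let $\om\subset\T^2$ be any nonempty open set, and let $s\ge s_0$, $\e_*>0$. Then there is $\delta>0$ such that, for all $U_{in},U_{end}\in X^s_0$ with
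\[
\|U_{in}\|_s+\|U_{end}\|_s\le\delta,
\]
there is a pressure $P\in C([0,T],H^{s+\frac12})$, supported in $[0,T]\times\om$, for which \eqref{WW} with $U(0)=U_{in}$ has a unique solution $U\in C([0,T],X_0^s)$, and
\[
U(T)=U_{end},\qquad \sup_{t\in[0,T]}\big(\|U(t)\|_s+\|P(t)\|_{H^{s+1/2}}\big)\le\e_*.
\]
\end{theorem}

Up to a shift of the index, these are the function spaces of \cite{ABH,Zhu}. The next result shows that Theorem \ref{thm:1} is not a perturbation of a linear statement, even if one allows a loss of derivatives.

\begin{theorem}[Failure of the linear test]\label{thm:2}
Let $T>0$, and assume that $\overline\om$ is disjoint from a circle $\{x_2=\mathrm{const}\}$.

$(i)$ There is a smooth datum in $X^0_0$ that no $P\in L^2((0,T)\times\om)$ steers to zero for the equation $\pa_tU=\mL U+(0,P)$.

$(ii)$ There are no $s\ge s_0$, $s'\geq s$ and $C>0$ such that every smooth $U_{in}$ which is small in $X^{s'}_0$ is steered to zero, for \eqref{WW}, by a pressure supported in $\om$ with $\sup_t\|P\|_{H^{s+1/2}}\le C\|U_{in}\|_{s'}$.
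\end{theorem}

\begin{remark}
Thus the control tends to zero with the data, but not at a linear rate. We do not estimate $\delta$ in terms of $\e_*$. The argument of Section \ref{sec:geo} is specific to the physical case $x\in\T^2$, and we make no claim for $\T^d$, $d\ge3$.
\end{remark}

\subsection{Description of the proof}

We use the return method of Coron \cite{Co}: we linearize around a nonzero controlled solution $\bar U$ that goes from rest to rest. This method was applied to quasi-linear hyperbolic systems in \cite{CGW}, and it was combined with a Nash-Moser theorem by Beauchard \cite{Be}. Here the work lies in finding $\bar U$.

Short capillary waves follow the geodesics of the free surface. On the flat torus the geodesics that avoid $\om$ are closed and have finitely many directions. On the graph of $\e\eta_1$ they feel a transversal force of size $\e^2$, which is the derivative of an average of $(\pa_e\eta_1)^2$, where $e$ is their direction. We choose $\eta_1$ so that none of these forces vanishes along the lines that avoid $\om$. Then, for all small $\e\neq0$, every geodesic passes over $\om$. This is an instance of Poincar\'e's breaking of resonant tori. For linear Schr\"odinger operators, the effect of such averages on concentration was studied by Maci\`a and Rivi\`ere \cite{MR}.

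It is easy to generate approximately the surface $\e\eta_1$. The difficulty is to come back \emph{exactly} to rest with a \emph{small} control, since by Theorem \ref{thm:2} there is no linear theory at rest in Sobolev spaces. We use regularity in time. Controlling the frequencies $|k|\le K$ costs $e^{CK}$. These frequencies oscillate in time at rate $|k|^{3/2}$, so a source of Gevrey class $5/4$ in time excites the frequencies $|k|>K$ only by $e^{-cK^{6/5}}$, which beats that cost. We prove that \eqref{WW} propagates this Gevrey regularity, with values in a fixed Sobolev space. As a consequence a solution of size $\delta$ can be reduced to size $\delta^{3/2}$ in a very short time, and we iterate. Iterations in time of this kind go back to Lebeau and Robbiano \cite{LR} (see \cite{Ma} for a survey). Gevrey controls are typical of the flatness approach \cite{MRR}, and time derivatives were used in energy estimates for capillary waves in \cite{RT}.

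Near $\bar U$ we control the linearized equation with tame estimates. High frequencies are absorbed by a strong damping in $\om$, which we estimate by an escape function (compare \cite{Doi}). The finitely many remaining modes are controlled while $\bar U$ is still at rest. Russell's argument \cite{Ru} then gives exact controls. As in \cite{BFH,BHM}, we conclude by a Nash-Moser-H\"ormander theorem, in the sharp form due to Baldi and Haus \cite{BH}.

\subsection{Byproduct: small waves with compact support in time}

We say that $\eta\in C^\infty(\T^2)$ \emph{has geometric control} if, for every geodesic $\gamma:[0,\infty)\to\{y=\eta(x)\}$ of unit speed, the projection of $\gamma$ on $\T^2$ meets $\om$.

\begin{theorem}[Reference trajectories]\label{thm:3}
Let $T>0$ and let $\om\subset\T^2$ be nonempty and open. There are $t_*\in(0,T)$ and, for all small $\e>0$, smooth solutions $(\bar U^\e,\bar P^\e)$ of \eqref{WW} on $[0,T]$ such that

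$(i)$ $\bar U^\e$ and $\bar P^\e$ vanish for $t\notin[T/3,2T/3]$, and $\bar P^\e$ is supported in $\om$;

$(ii)$ $(\bar U^\e,\bar P^\e)\to0$ in $C^\infty([0,T]\times\T^2)$ as $\e\to0$;

$(iii)$ $\bar\eta^\e(t_*)$ has geometric control.
\end{theorem}

\subsection{Organization of the paper}

Section \ref{sec:lin} computes the linearized operator. Section \ref{sec:geo} constructs almost flat surfaces with geometric control, and Section \ref{sec:ret} shows how to return to rest. Section \ref{sec:con} solves the linear control problem. The three theorems are proved in Section \ref{sec:proof}. The appendices, which use only Section \ref{sec:lin}, contain the linear and nonlinear Cauchy theory, the statement of the Nash-Moser theorem, and the estimates for $G(\eta)$.

\section{The linearized operator}\label{sec:lin}

Let $U=(\eta,\psi)$ be a path, not necessarily a solution. Write $G=G(\eta)$ and
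\begin{gather*}
B:=J^{-2}(G\psi+\nabla\eta\cdot\nabla\psi),\qquad V:=\nabla\psi-B\nabla\eta,\qquad a:=g+\pa_tB+V\cdot\nabla B,\\
L\zeta:=-\dv\big(J^{-1}\nabla\zeta-J^{-3}(\nabla\eta\cdot\nabla\zeta)\nabla\eta\big).
\end{gather*}
Given $H=(\zeta,\varphi)$, let $w=(\zeta,u):=\mM H:=(\zeta,\varphi-B\zeta)$ be Alinhac's good unknown. The classical formula $G'(\eta)[\zeta]\psi=-G(B\zeta)-\dv(V\zeta)$ gives, as in Lannes \cite{La},
\begin{equation}\label{dF}
\mF'(U)H=\big(D,\ BD-V\cdot\nabla u-(g+V\cdot\nabla B)\zeta-L\zeta\big),\qquad D:=Gu-\dv(V\zeta).
\end{equation}
Therefore
\begin{equation}\label{conj}
\pa_tH-\mF'(U)H=R\quad\Longleftrightarrow\quad\mP_0w=\mM R,
\end{equation}
where, for $\mu\ge0$ and a real function $\chi\in C_c^\infty(\om)$ to be chosen,
\begin{equation}\label{Pmu}
\mP_\mu w:=\big(\pa_t\zeta+\dv(V\zeta)-Gu,\ \ \pa_tu+V\cdot\nabla u+a\zeta+L\zeta+\mu\chi^2u\big).
\end{equation}
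Note that $\mM(0,P)=(0,P)$, and that the damping $-\mu\chi^2u$ is a pressure supported in $\om$. The mean of $\zeta$ is conserved when the first component of the source has zero mean.

The operators $\fG:=G+\Pi_0$ and $\fL:=L+\Pi_0$ are self-adjoint and positive. For smooth $\eta$, $G$ is a classical pseudo-differential operator of order $1$ (see \cite{LU,AM}). It is given by the first two terms of its symbol up to an operator of order $-1$, and in any fixed Sobolev space the corresponding bounds involve finitely many derivatives of $\eta$. The principal symbols are
\begin{equation}\label{symb}
\fG:\ Jp,\qquad \fL:\ J^{-1}p^2,\qquad p(x,\xi):=\big(|\xi|^2-J^{-2}(\nabla\eta\cdot\xi)^2\big)^{1/2}.
\end{equation}
The Hamiltonian flow of $p$ is the geodesic flow of the graph of $\eta$. We write $\{p,b\}:=\nabla_\xi p\cdot\nabla_xb-\nabla_xp\cdot\nabla_\xi b$.

In the appendices we fix a universal number $m\ge6$, which bounds all losses of derivatives on the coefficients, and a small $\delta_*>0$. We set
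\[
s_0:=4m+7,\qquad N_s:=1+|U|_{s+m}.
\]
A path $U$ is \emph{admissible} if $U\in H^1([0,T],X^s_0)$ for all $s$ and $|U|_{2m}\le\delta_*$. For admissible paths, $N_s$ is bounded when $s\le m$.

\section{Geometric control on almost flat surfaces}\label{sec:geo}

After a translation, $\om$ contains the open disc of centre $0$ and radius $\rho\in(0,1)$. Let $\Gamma$ be a set containing one vector from each pair $\pm k$ of primitive vectors of $\Z^2$ with $|k|\le\pi/\rho$. A line of irrational slope is dense in $\T^2$. A line of rational slope is a circle $C_k(y):=\{k\cdot x=y \bmod 2\pi\}$ with $k$ primitive. It has direction $k^\perp$, length $2\pi|k|$, and distance $\mathrm{dist}(y,2\pi\Z)/|k|$ from the origin. Hence
\begin{equation}\label{lines}
\text{every line that avoids $\om$ is a circle $C_k(y)$ with $k\in\Gamma$, $y\in[\rho,2\pi-\rho]$.}
\end{equation}
Let $A_k[\eta](y)$ be the mean of $(k^\perp\cdot\nabla\eta)^2$ over $C_k(y)$. Consider the following condition, which is open in $C^2(\T^2)$:
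\begin{equation}\label{lens}
\pa_yA_k[\eta](y)>0\qquad\forall k\in\Gamma,\ \ y\in[\rho,2\pi-\rho].
\end{equation}

\begin{lemma}\label{lem:lens}
There is a trigonometric polynomial with zero mean that satisfies \eqref{lens}.
\end{lemma}

\begin{proof}
Take a smooth, positive, $2\pi$-periodic function $v$ with $v'>0$ on $[\rho,2\pi-\rho]$, and $n\in\Z^2$ with $n\cdot k^\perp\ne0$ for all $k\in\Gamma$. For a large integer $N$ let
\[
\eta(x):=N^{-1}\alpha(x)\sin(Nn\cdot x),\qquad \alpha(x):=\Big(\sum_{k'\in\Gamma}v(k'\cdot x)\Big)^{1/2}.
\]
Then
\[
(k^\perp\cdot\nabla\eta)^2=\tfrac12(n\cdot k^\perp)^2\alpha^2+\tfrac12N^{-2}(k^\perp\cdot\nabla\alpha)^2+\re(c_Ne^{2iNn\cdot x}),
\]
with $c_N$ bounded in $C^\infty$. Integrating by parts along $C_k(y)$, we see that the mean of the last term tends to zero in $C^1_y$. For $k'\ne k$ the mean of $v(k'\cdot x)$ over $C_k(y)$ does not depend on $y$, because $k'\cdot k^\perp$ is a nonzero integer. Thus $\pa_yA_k[\eta]\to\frac12(n\cdot k^\perp)^2v'$ uniformly, and \eqref{lens} holds for large $N$. Approximate $\eta$ by a trigonometric polynomial and subtract the mean.
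\end{proof}

\begin{lemma}\label{lem:GCC}
Let $\eta_1$ satisfy \eqref{lens}, and let $\eta^\e$ be smooth functions with $\e^{-1}\eta^\e\to\eta_1$ in $C^2$ as $\e\to0$. Then $\eta^\e$ has geometric control for all small $\e>0$.
\end{lemma}

\begin{proof}
On the compact level set $\{p=1\}$ the geodesic flow satisfies, uniformly,
\begin{equation}\label{flow}
\dot x=\xi+O(\e^2),\qquad \dot\xi=\e^2\Big(\tfrac12\nabla_x(\xi\cdot\nabla\eta_1)^2+o(1)\Big).
\end{equation}
Suppose that the statement fails along a sequence $\e\to0$. The limit set of a forward orbit that avoids $\om$ contains an orbit that avoids $\om$ for all $t\in\R$. Fix such an orbit for each $\e$.

By \eqref{flow}, any limit of points of these orbits generates a straight line that avoids $\om$. By \eqref{lines}, the orbits therefore lie within distance $o(1)$ of the set
\[
\big\{(x,\pm k^\perp/|k|):\ k\in\Gamma,\ k\cdot x\in[\rho,2\pi-\rho]\bmod2\pi\big\}.
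\]
There are finitely many directions, so for small $\e$ the vector $k$ and the sign are constant along each orbit. In any time interval of length $2\pi|k|$, the orbit runs once around a circle $C_k(y)$ with $y\in[\rho,2\pi-\rho]$, up to $o(1)$. By \eqref{flow} and \eqref{lens}, in that interval $k\cdot\xi$ increases by
\[
\e^2\big(\pi|k|\,\pa_yA_k[\eta_1](y)+o(1)\big)\ge c\,\e^2 .
\]
Hence $k\cdot\xi$ is unbounded along the orbit, which is impossible.
\end{proof}

\begin{lemma}[Escape function]\label{lem:esc}
If $\eta$ has geometric control, there are $\chi\in C_c^\infty(\om)$ and a smooth real function $b(x,\xi)$, homogeneous of degree $0$ in $\xi\ne0$, such that $\{p,b\}+\chi^2>0$.
\end{lemma}

\begin{proof}
Let $\Phi_t$ be the flow of $p$. By compactness there are $\chi$ and $T_0$ such that $\int_0^{T_0}\chi^2\circ\Phi_t\,dt>0$ everywhere. The function $b:=T_0^{-1}\int_0^{T_0}(T_0-t)\chi^2\circ\Phi_t\,dt$ satisfies $\{p,b\}+\chi^2=T_0^{-1}\int_0^{T_0}\chi^2\circ\Phi_t\,dt$.
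\end{proof}

\section{Return to rest}\label{sec:ret}

Let $Y_0:=X_0^{s_0}$ and $Y_1:=X_0^{s_0+3/2}$. By Lemma \ref{lem:an}, $\mN$ is analytic from a ball of $Y_1$ to $Y_0$. Let $\Om$ be the Fourier multiplier
\[
\Om_k:=\big(G_k(g+|k|^2)\big)^{1/2},\qquad G_k:=|k|\tanh(h|k|),
\]
with $G_k=|k|$ if $h=\infty$. Then $\mL^2=-\Om^2$. In this section we give $X_0^s$ the equivalent norm
\begin{equation}\label{unit}
\Big(|\psi_0|^2+\sum_{k\ne0}|k|^{2s+1}\big(\Om_k^2G_k^{-2}|\eta_k|^2+|\psi_k|^2\big)\Big)^{1/2},
\end{equation}
for which $e^{t\mL}$ is unitary and $\|\mL w\|=\|\Om w\|$.

Let $\sigma:=5/4$ and $1\le r\le2$. For a smooth function of time with values in a Banach space $Y$ define
\[
[f(t)]_{r,Y}:=\sum_{j\ge0}\gamma_j(r)\|\pa_t^jf(t)\|_Y,\qquad \gamma_j(r):=\Big(\frac{r^j}{j!}\Big)^\sigma,\qquad e_r(\nu):=\exp(\sigma r|\nu|^{1/\sigma}).
\]
For a pressure we write $[P]_r:=[(0,P)]_{r,Y_0}$. These norms are submultiplicative, because $\binom jl\gamma_j\le\gamma_l\gamma_{j-l}$. If $r'=re^{-\tau}\ge1$ with $\tau>0$, then $\gamma_j(r')=e^{-\sigma j\tau}\gamma_j(r)$. From this and the exponential series,
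\begin{equation}\label{conv}
\sum_j\gamma_j(r)|\nu|^j\le e_r(\nu),\qquad e_{r'}(\nu)\lesssim\tau^{-\sigma}\sup_j\gamma_j(r)|\nu|^j,\qquad[\pa_tf]_{r',Y}\lesssim\tau^{-\sigma}[f]_{r,Y}.
\end{equation}

\subsection{Step 1. Gevrey estimates in time}

\begin{lemma}\label{lem:Gev}
There are $\delta_0,C>0$ with the following properties. Let $(U,P)$ be a smooth solution of \eqref{eq} on $[0,T]$ with $|U|_{s_0+m}\le\delta_*$.

$(i)$ At any time at which $[U]_{r,Y_1}\le\delta_0$ one has $[U]_{r,Y_1}\le C([\pa_tU]_{r,Y_0}+\|U\|_{Y_0}+[P]_r)$.

$(ii)$ Let $r(t):=re^{-(t-t_0)}\in[1,2]$ on $[t_0,t_1]$. If
\[
d:=[U(t_0)]_{r,Y_1}+\sup_{[t_0,t_1]}\big([P]_r+[\pa_tP]_r\big)\le\delta_0,
\]
then $[U(t)]_{r(t),Y_1}\le Cd$ on $[t_0,t_1]$.
\end{lemma}

\begin{proof}
We truncate all the series at $j\le n$, so that they are finite and continuous in $t$, and we prove bounds independent of $n$. Let
\[
\mathsf a:=[U]_{r,Y_1},\qquad\mathsf b:=[\pa_tU]_{r,Y_0},\qquad\mathsf p:=[P]_r+[\pa_tP]_r .
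\]
A prime denotes the same sum with $j\gamma_j$ in place of $\gamma_j$. One has $[fg]'\le[f]'[g]+[f][g]'$. Expanding $\mN$ in power series we get, for small $\mathsf a$,
\begin{equation}\label{NGev}
[\mN(U)]_{r,Y_0}\lesssim\mathsf a^2,\qquad[\mN(U)]'_{r,Y_0}\lesssim\mathsf a\mathsf a',\qquad[\mN'(U)]_{r,L(Y_1,Y_0)}\lesssim\mathsf a .
\end{equation}
Apply the elliptic inequality $\|w\|_{Y_1}\lesssim\|\mL w\|_{Y_0}+\|w\|_{Y_0}$ to $w=\pa_t^jU$. Use $\mL U=\pa_tU-(0,P)-\mN(U)$ and $j\gamma_j\lesssim\gamma_{j-1}$. For small $\mathsf a$ the nonlinear terms are absorbed, and
\begin{equation}\label{ell}
\mathsf a\lesssim\mathsf b+\|U\|_{Y_0}+[P]_r,\qquad\mathsf a'\lesssim\mathsf b'+\mathsf b+\mathsf p .
\end{equation}
This proves $(i)$.

From now on all weights are computed at $r(t)$. The function $H_j:=\pa_t^{j+1}U$ solves
\[
\pa_tH_j-\mF'(U)H_j=R_j:=(0,\pa_t^{j+1}P)+\sum_{l=1}^j\binom jl\big(\pa_t^l\mN'(U)\big)\pa_t^{j+1-l}U .
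\]
Put $i:=j+1-l$. For $1\le l\le j$ one has $\binom jl\ge i$, whence
\[
\binom jl\gamma_j=r(t)^{-\sigma}\,i^\sigma\binom jl^{1-\sigma}\gamma_l\gamma_i\le\gamma_l\cdot i\gamma_i .
\]
Since $l,i\le n$, \eqref{NGev} gives $\sum_j\gamma_j\|R_j\|_{Y_0}\lesssim\mathsf p+\mathsf a\mathsf a'$.

By \eqref{conj} and Lemma \ref{lem:WP}, $\|H_j(t)\|_{Y_0}\lesssim\|H_j(t_0)\|_{Y_0}+\int_{t_0}^t\|R_j\|_{Y_0}$, with a constant independent of $j$. Moreover $\gamma_j(r(t))=e^{-\sigma j(t-t')}\gamma_j(r(t'))$. Hence
\[
\gamma_j\|H_j\|_{Y_0}(t)+\int_{t_0}^tj\gamma_j\|H_j\|_{Y_0}\lesssim\gamma_j\|H_j\|_{Y_0}(t_0)+\int_{t_0}^t\gamma_j\|R_j\|_{Y_0}.
\]
The equation gives $\mathsf b(t_0)\lesssim d$. Summing over $j$ and using \eqref{ell} we obtain
\[
\mathsf b(t)+\int_{t_0}^t\mathsf b'\lesssim d+\int_{t_0}^t\mathsf a\,(\mathsf b'+\mathsf b+d).
\]
As long as $\mathsf a$ stays below a small constant, we absorb $\mathsf a\mathsf b'$ and get $\mathsf b\lesssim d$ from Gronwall's lemma. Then $\|U\|_{Y_0}\lesssim d$ by integration, and $\mathsf a\lesssim d$ by \eqref{ell}. If $\delta_0$ is small, a continuity argument gives $(ii)$.
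\end{proof}

\subsection{Step 2. Control of low frequencies at rest}

Fix a nonzero real $\chi_0\in C_c^\infty(\om)$. Fix also an even function $\kappa\ge0$ of Gevrey class $9/8$, supported in $[-1,1]$, with $\kappa(0)=1$ and $\hat\kappa\ge0$; a convolution square will do. Since $\hat\kappa(\nu)\lesssim\exp(-c|\nu|^{8/9})$, Young's inequality gives
\begin{equation}\label{kappa}
\int_\R e_2(\nu)\,\tau\hat\kappa(\tau\nu)\,d\nu\le\exp(C\tau^{-8}),\qquad0<\tau\le1 .
\end{equation}
In the rest of this section $M$ denotes any quantity $\exp(C(K+\tau^{-8}))$, where $C$ may change from line to line.

\begin{lemma}\label{lem:rest}
Let $0<\tau\le1$, $K\ge1$, $1\le r\le2$, and $\|e_r(\Om)w_0\|_{Y_0}\le\delta$. There is a smooth real function $Q$, supported in $[0,3\tau]\times\supp\chi_0$, such that
\[
w_1:=w_0+\int e^{-t\mL}(0,Q(t))\,dt
\]
satisfies $\Pi_Kw_1=0$ and $\|e_r(\Om)w_1\|_{Y_0}\le M\delta$. For all $s$, the Fourier transform of $Q$ in time satisfies
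\begin{equation}\label{Qhat}
\|\hat Q(\nu)\|_{H^s}\le C_sM\delta/e_r(\nu).
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi_0$ be the function with Fourier transform $1/e_r$, and let $\phi(t):=\kappa(t/\tau)\phi_0(t)$. Then $\phi$ is smooth, real, even and supported in $[-\tau,\tau]$. Its transform is the convolution of $1/e_r$ with the probability density $\tau\hat\kappa(\tau\nu)/2\pi$. Since $e_r(\nu+\nu')\le e_r(\nu)e_r(\nu')$, \eqref{kappa} and Jensen's inequality give
\begin{equation}\label{phi}
M^{-1}\le e_r(\nu)\hat\phi(\nu)\le M .
\end{equation}
Thus $v:=-\hat\phi(\Om)^{-1}\Pi_Kw_0$ satisfies $\|v\|_{Y_0}\le M\delta$.

Consider the operator $\mC f:=\Pi_K\int_\tau^{2\tau}e^{-t\mL}(0,\chi_0f(t))\,dt$, from $L^2((\tau,2\tau)\times\T^2)$ to $\Pi_KX_0^{-1/2}$ with the norm \eqref{unit}. Its adjoint is $\mC^*z=\chi_0q$, where $q(t)$ is the second component of $e^{t\mL}z$. Computing mode by mode, we find $\int_\tau^{2\tau}\|q\|_{L^2}^2dt\gtrsim\tau^3\|z\|^2$. For each $t$, $q(t)$ has frequencies $|k|\le K$, so the spectral inequality \cite{LR,JL} gives $\|q\|_{L^2}\le e^{CK}\|\chi_0q\|_{L^2}$. Hence $\mC\mC^*\ge M^{-1}$.

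Let $f:=\chi_0\,\mC^*(\mC\mC^*)^{-1}v$, extended by zero in time. It is $\chi_0^2$ times a trigonometric polynomial in $x$ of degree $K$, so that $\|f\|_{L^1H^s}\le C_sM\delta$. Take the time convolution $Q:=\phi*f$. Then
\[
w_1=w_0+\hat\phi(\Om)\int e^{-t\mL}(0,f(t))\,dt,\qquad\Pi_Kw_1=\Pi_Kw_0+\hat\phi(\Om)v=0,
\]
and both estimates follow from \eqref{phi}.
\end{proof}

\begin{remark}[Approximate controllability at rest]\label{rem:app}
Since $\Om_k^{1/\sigma}\gtrsim|k|^{6/5}$, one has $\|w_1\|_{Y_0}\le M\delta\exp(-cK^{6/5})$. Therefore, if $w_0$ is a trigonometric polynomial and $\tau$ is fixed, $w_1\to0$ in $Y_0$ as $K\to\infty$.
\end{remark}

\subsection{Step 3. Superlinear reduction of the size}

By Lemma \ref{lem:Cauchy} there is $\delta_1>0$ such that every smooth $P$ with $\|P\|_{L^2H^{s_0+m+1/2}}\le2\delta_1$ generates from rest a smooth solution with $|U|_{s_0+m}\le\delta_*$.

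\begin{lemma}\label{lem:step}
Let $\delta>0$ be small enough, $\tau:=|\log\delta|^{-1/20}$, $e^{9\tau}\le r\le2$, and $t_1:=t_0+3\tau\le T$. Let $P$ be smooth, with $P=0$ for $t\ge t_0$ and $\|P\|_{L^2H^{s_0+m+1/2}}\le\delta_1$. Assume that the solution $U$ generated by $P$ satisfies $[U(t_0)]_{r,Y_1}\le\delta$.

Then there is a smooth $Q$, supported in $[t_0,t_1]\times\supp\chi_0$, with $\|Q\|_{C^j}\le C_j\delta^{1/2}$ for all $j$, such that the solution $\tilde U$ generated by $P+Q$ satisfies
\[
[\tilde U(t_1)]_{re^{-9\tau},Y_1}\le\delta^{3/2}.
\]
\end{lemma}

\begin{proof}
Shift time so that $t_0=0$. Let $r_i:=re^{-i\tau}$ and $K:=|\log\delta|^{9/10}$. As $\delta\to0$,
\begin{equation}\label{Mdelta}
M=\delta^{-o(1)},\qquad\tau K^{6/5}=|\log\delta|^{103/100}.
\end{equation}
By Lemma \ref{lem:Gev}, $[U]_{r_3,Y_1}\lesssim\delta$ on $[0,t_1]$. Let $\theta$ be the multiple of $\kappa(t/\tau-1)$ with integral $1$, and let $\Theta(t):=1-\int_0^t\theta$. By \eqref{conv} and \eqref{kappa}, $[\theta]_{2,\R}+[\Theta]_{2,\R}\le M$. Define
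\[
w_0:=\int\theta(t)e^{-t\mL}U(t)\,dt .
\]
Integration by parts gives $\mL^jw_0=\int e^{-t\mL}\pa_t^j(\theta U)\,dt$, so that $\sum_j\gamma_j(r_3)\|\Om^jw_0\|_{Y_0}\le M\delta$. By \eqref{conv}, $\|e_{r_4}(\Om)w_0\|_{Y_0}\le M\delta$.

Let $Q,w_1$ be given by Lemma \ref{lem:rest} with radius $r_4$. From \eqref{Qhat} we get the stated $C^j$ bounds, and also
\[
[Q]_{r_5}+[\pa_tQ]_{r_5}\le M\delta\int(1+|\nu|)\frac{e_{r_5}(\nu)}{e_{r_4}(\nu)}\,d\nu\le M\delta .
\]
Hence $\tilde U$ exists, it equals $U$ for $t\le0$, and Lemma \ref{lem:Gev} gives $[\tilde U]_{r_8,Y_1}\le M\delta$ on $[0,t_1]$.

Write $\tilde U-\Theta U=W_1+W_2$, where $W_1,W_2$ vanish for $t\le0$ and
\[
(\pa_t-\mL)W_1=\theta U+(0,Q),\qquad(\pa_t-\mL)W_2=\mN(\tilde U)-\Theta\mN(U).
\]
Both sources are smooth and vanish for $t\le0$. We differentiate the second equation in time and use Duhamel's formula and \eqref{NGev}. This gives $[W_2(t_1)]_{r_8,Y_0}\le M\delta^2$.

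For $t\ge t_1$ we have $W_1(t)=e^{t\mL}w_1$. Since $\Pi_Kw_1=0$,
\[
[W_1(t_1)]_{r_8,Y_0}\lesssim\tau^{-1}\|e_{r_5}(\Om)w_1\|_{Y_0}\le M\delta\exp(-c\tau K^{6/5})\le M\delta^2 .
\]
As $\Theta=0$ near $t_1$, we have proved $[\tilde U(t_1)]_{r_8,Y_0}\le M\delta^2$. The pressure vanishes to infinite order at $t_1$. Thus Lemma \ref{lem:Gev}$(i)$ and \eqref{conv} give $[\tilde U(t_1)]_{r_9,Y_1}\le M\delta^2$, and we conclude by \eqref{Mdelta}.
\end{proof}

\section{Controllability}\label{sec:con}

In this section $\bar U$ is a fixed smooth path such that $|\bar U|_{2m}\le\delta_*/4$, $\bar U=0$ on $[0,T/3]$, and $\bar\eta(t_*)$ has geometric control for some $t_*\in(0,T)$. Constants may depend on $\bar U$. Take $\chi,b$ from Lemma \ref{lem:esc}, applied to $\bar\eta(t_*)$. By continuity there are an interval $I$ around $t_*$ and $c_0,\delta_2>0$ such that
\begin{equation}\label{esc}
\{p,b\}+\chi^2\ge2c_0\qquad\forall t\in I
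\end{equation}
for every admissible $U$ with $|U-\bar U|_{2m}\le\delta_2$, where $p$ is computed from $\eta(t)$. We consider only such paths $U$.

\begin{lemma}[Absorption of high frequencies]\label{lem:damp}
Let $k\ge1$ be an integer and $\mu\ge1$. Every solution of $\mP_\mu w=0$ satisfies
\[
\|w(T)\|_{3k}\le C_k\,\mu^{-1/2}\|w(0)\|_{3k}+C_{k,\mu}N_{3k}\|w(0)\|_0,
\]
where $C_k$ does not depend on $\mu$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:WP} and density we may assume that $w$ is smooth in $x$. Constants without the index $\mu$ are independent of $\mu$.

\emph{The energy level.} First let $\mP_\mu w=f$, and set $\ell:=\sup_t\|w\|_{-1/2}$. We claim that
\begin{equation}\label{obs}
\int_I\|w\|_0^2\,dt\lesssim\frac1\mu\Big(\|w(0)\|_0+\int_0^T\|f\|_0\Big)^2+\mu^3\ell^2 .
\end{equation}
Let $Z(t)$ be the skew-adjoint part of the operator of order $0$ with symbol $iz$, where $z:=-\frac23J^{-1}b$ is cut off near $\xi=0$. Define
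\[
Y:=\fG Z+c_0-\chi^2,\qquad\Xi(t):=\re\la u,Y\zeta\ra .
\]
Since $Y$ has order $1$, $|\Xi|\lesssim\ell\|w\|_0$. The leading terms of the system are $\pa_t\zeta=\fG u$ and $\pa_tu=-\fL\zeta$. The operators $\pa_tY$ and $[V\cdot\nabla,Y]$ have order $1$. With the integrable function $\beta_0$ of \eqref{beta}, we get
\[
\Xi'=\re\la u,Y\fG u\ra-\re\la\fL\zeta,Y\zeta\ra+O\big((\beta_0+\mu)\ell\|w\|_0+\ell\|f\|_0\big).
\]
The operator $\fG Z\fG$ is skew-adjoint and $[\fG,\chi]$ has order $0$. Hence
\[
\re\la u,Y\fG u\ra=c_0\la\fG u,u\ra-\la\fG\chi u,\chi u\ra+O(\ell^2).
\]
Next, $2\re\la\fL\zeta,\fG Z\zeta\ra$ is the quadratic form of $\fL\fG Z-Z\fG\fL=[\fL\fG,Z]+Z[\fL,\fG]$. By \eqref{symb}, this operator has order $2$ and principal symbol
\[
\{p^3,z\}+z\{J^{-1}p^2,Jp\}=3p^2\{p,z\}+3J^{-1}p^2z\{p,J\}=3J^{-1}p^2\{p,Jz\}=-2J^{-1}p^2\{p,b\}.
\]
Thus the form $-\re\la\fL\zeta,Y\zeta\ra$ has principal symbol $J^{-1}p^2(\{p,b\}+\chi^2-c_0)$. For $t\in I$ this is positive and elliptic, by \eqref{esc}. G\aa rding's inequality yields, on $I$,
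\[
\Xi'\ge c\|w\|_0^2-C\|\chi u\|_{H^{1/2}}^2-C(\beta_0+\mu)\ell\|w\|_0-C\ell\|f\|_0 .
\]
Only a universal number of derivatives of $\eta$ enters this calculation, and $m$ is taken larger than this number.

Let $d:=\|w(0)\|_0+\int\|f\|_0+\mu^{1/2}\ell$. By \eqref{energy}, $\sup_t\|w\|_0\lesssim d$ and $\int\|\chi u\|_{H^{1/2}}^2\lesssim d^2/\mu$. Integrating over $I$ we get $\int_I\|w\|_0^2\lesssim d^2/\mu+\mu\ell d$, which implies \eqref{obs}.

\emph{Higher levels.} Now let $\mP_\mu w=0$. Let $w_k:=\mA^kw$ and $f_k:=\mP_\mu w_k$, as in Lemma \ref{lem:en}, and put
\[
\Lambda:=\sup_t\big(\|w\|_{3k-1/2}+N_{3k}\|w\|_0\big).
\]
By Lemma \ref{lem:en}$(ii)$, $\|w_k\|_{-1/2}\lesssim\Lambda$, the norms $\|w_k\|_0$ and $\|w\|_{3k}$ are comparable up to $C_k\Lambda$, and
\[
\int_t^{t'}\|f_k\|_0\le C_k\int_t^{t'}\beta_0\|w\|_{3k}+C_{k,\mu}\Lambda .
\]
Applying \eqref{energy} to $w_k$, and then Gronwall's lemma, we obtain
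\begin{equation}\label{fw}
\|w(t')\|_{3k}\le C_k\|w(t)\|_{3k}+C_{k,\mu}\Lambda\qquad\forall t\le t'.
\end{equation}
In particular $\int_0^T\|f_k\|_0\le C_k\|w(0)\|_{3k}+C_{k,\mu}\Lambda$. We apply \eqref{obs} to $w_k$, and we average \eqref{fw}, with $t'=T$, over $t\in I$. The result is
\[
\|w(T)\|_{3k}\le C_k\mu^{-1/2}\|w(0)\|_{3k}+C_{k,\mu}\Lambda .
\]
By interpolation and Lemma \ref{lem:WP}, $\Lambda\le\e\|w(0)\|_{3k}+C_{k,\mu,\e}N_{3k}\|w(0)\|_0$ for every $\e>0$. Choose $\e$ so that $C_{k,\mu}\,\e\le\mu^{-1/2}$.
\end{proof}

Fix $\chi_1\in C_c^\infty(\om)$ equal to $1$ on $\supp\chi\cup\supp\chi_0$.

\begin{lemma}[Null controllability of $\mP_0$]\label{lem:null}
Let $k_*\ge2$ be an integer, and let $\delta_2$ be small enough, depending on $k_*$. There is a linear map $w_0\mapsto(w,f)$, defined on $X_0^{3k_*}$, such that $w,f$ are continuous in time,
\[
\mP_0w=(0,\chi_1f),\qquad w(0)=w_0,\qquad w(T)=0,
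\]
and, for all $s\in[6,3k_*]$,
\begin{equation}\label{null}
\sup_t\big(\|w\|_s+\|f\|_{H^{s+1/2}}\big)\lesssim\|w_0\|_s+N_s\|w_0\|_6 .
\end{equation}
\end{lemma}

\begin{proof}
Let $S_\mu(t,t')$ be the propagator of $\mP_\mu$, and $S:=S_0$. By Lemmas \ref{lem:damp} and \ref{lem:WP} we can fix $\mu$ so large that
\[
\|S(0,T)S_\mu(T,0)v\|_{3k}\le\tfrac18\|v\|_{3k}+CN_{3k}\|v\|_0,\qquad1\le k\le k_* .
\]
Since $N_3$ is bounded, we can then fix $K$ so large that $\mK_1:=S(0,T)S_\mu(T,0)(1-\Pi_K)$ has norm at most $1/4$ on $X_0^3$.

By Remark \ref{rem:app}, applied to a basis of $\Pi_KX_0^3$, there is a linear map $v\mapsto Q_v$ with the following properties. The function $Q_v$ depends only on $\Pi_Kv$, it is smooth and supported in $[0,T/3]\times\supp\chi_0$, and
\[
\Big\|\Pi_Kv+\int e^{-t\mL}(0,Q_v)\,dt\Big\|_3\le\tfrac18\|v\|_3 .
\]
Define $\mK_2v:=\Pi_Kv+\int S(0,t)(0,Q_v)\,dt$. When $U=\bar U$, one has $S(0,t)=e^{-t\mL}$ for $t\le T/3$. By the last assertion of Lemma \ref{lem:WP}, $\mK_2$ has norm at most $1/4$ on $X_0^3$ if $\delta_2$ is small. Also $\|\mK_2v\|_{3k}\lesssim N_{3k}\|v\|_0$. Thus $\mK:=\mK_1+\mK_2$ satisfies
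\[
\|\mK v\|_3\le\tfrac12\|v\|_3,\qquad\|\mK v\|_{3k}\le\tfrac12\|v\|_{3k}+CN_{3k}\|v\|_3 .
\]
By induction $\|\mK^jw_0\|_{3k}\le2^{-j}(\|w_0\|_{3k}+2CjN_{3k}\|w_0\|_3)$. Therefore $v:=\sum_{j\ge0}\mK^jw_0$ solves $(1-\mK)v=w_0$, and $\|v\|_{3k}\lesssim\|w_0\|_{3k}+N_{3k}\|w_0\|_3$ for $1\le k\le k_*$.

Let $w^\sharp=(\zeta^\sharp,u^\sharp):=S_\mu(t,0)(1-\Pi_K)v$, and define
\[
w(t):=w^\sharp(t)+S(t,0)\Big(\Pi_Kv-\mK v+\int_0^tS(0,t')(0,Q_v)\,dt'\Big),\qquad f:=Q_v-\mu\chi^2u^\sharp .
\]
Then $\mP_0w=(0,f)=(0,\chi_1f)$ and $w(0)=v-\mK v=w_0$. Moreover $S(0,T)w(T)=\mK_1v+\mK_2v-\mK v=0$. Lemma \ref{lem:WP} gives \eqref{null} for $s=3k$, with $\|w_0\|_3$ in place of $\|w_0\|_6$. The other values of $s$ follow from Lemma \ref{lem:int}, applied at each fixed time.
\end{proof}

For $a\ge0$ we define Banach spaces $E_a$ and $F_a$ by the norms
\begin{equation}\label{EF}
\begin{aligned}
\|(H,f)\|_{E_a}&:=|H|_{a+6}+\sup_t\|f(t)\|_{H^{a+13/2}},\\
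\|(R,H_{in},H_{end})\|_{F_a}^2&:=\|R\|^2_{L^2([0,T],X^{a+6})}+\|H_{in}\|^2_{a+6}+\|H_{end}\|_{a+6}^2 .
\end{aligned}
\end{equation}
Here $H,f$ are continuous in time, and $H,R,H_{in},H_{end}$ take values in $X_0^{a+6}$.

\begin{theorem}[Tame right inverse]\label{thm:inv}
Let $a_*>0$, and let $\delta_2$ be small enough, depending on $a_*$. For every admissible $U$ with $|U-\bar U|_{2m}\le\delta_2$ there is a linear map $\bg=(R,H_{in},H_{end})\mapsto(H,f)$, from $\bigcap_aF_a$ to $E_{a_*}$, such that
\[
\pa_tH-\mF'(U)H-(0,\chi_1f)=R,\qquad H(0)=H_{in},\qquad H(T)=H_{end},
\]
and $\|(H,f)\|_{E_a}\lesssim\|\bg\|_{F_a}+N_{a+6}\|\bg\|_{F_0}$ for all $a\in[0,a_*]$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:WP} solve $\mP_0w^\flat=\mM R$, $w^\flat(T)=\mM(T)H_{end}$. Apply Lemma \ref{lem:null}, with $3k_*\ge a_*+6$, to $w_0:=\mM(0)H_{in}-w^\flat(0)$. By \eqref{conj}, $H:=\mM^{-1}(w^\flat+w)$ and $f$ solve the problem. The operators $\mM^{\pm1}$ are tame of order $0$ on the scale $X^s$, which gives the bounds for $H$ and $f$. The bound for $\pa_tH$ follows from the equation, because $\mF'(U)$ is tame of order at most $2$ by \eqref{dF} and Appendix C.
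\end{proof}

\section{Proofs}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:3}}

Let $\eta_1$ be given by Lemma \ref{lem:lens}. Fix $\tau>0$ so small that $t_*:=T/3+3\tau<T/2$ and $e^{-4\tau}\ge3/4$. Apply Lemma \ref{lem:rest} with $r=2$ and $w_0=-e^{-3\tau\mL}(\eta_1,0)$, and let $P^1(t):=Q(t-T/3)$. Let $U^1=(\eta^1,\psi^1)$ solve $\pa_tU^1=\mL U^1+(0,P^1)$, $U^1(0)=0$. Then
\[
U^1(t_*)=(\eta_1,0)+e^{3\tau\mL}w_1 .
\]
By Remark \ref{rem:app} we can fix $K$ so large that $\eta^1(t_*)$ satisfies \eqref{lens}.

Let $U^\e$ be the solution of \eqref{eq} generated from rest by $\e P^1$. By Lemma \ref{lem:Cauchy}, $|U^\e|_s=O(\e)$ for each $s$. By Duhamel's formula, $U^\e=\e U^1+O(\e^2)$ in $Y_0$. Lemma \ref{lem:GCC} then shows that $\eta^\e(t_*)$ has geometric control for small $\e$. By \eqref{Qhat}, $[P^1]_r+[\pa_tP^1]_r$ is bounded for $r=2e^{-\tau}$. Lemma \ref{lem:Gev}, applied on $[T/3,t_*]$, gives
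\[
[U^\e(t_*)]_{3/2,Y_1}\le d_0:=C\e .
\]

Starting from $t_0:=t_*$ and $r_0:=3/2$, define
\[
d_{n+1}:=d_n^{3/2},\qquad\tau_n:=|\log d_n|^{-1/20},\qquad t_{n+1}:=t_n+3\tau_n,\qquad r_{n+1}:=r_ne^{-9\tau_n}.
\]
Then $\sum\tau_n\lesssim|\log\e|^{-1/20}$ and $\sum d_n^{1/2}\lesssim\e^{1/2}$. For small $\e$ we have $r_n\ge1$ for all $n$, and $t_\infty:=\lim t_n<2T/3$.

We apply Lemma \ref{lem:step} repeatedly. It gives pressures $Q_n$, supported in $[t_n,t_{n+1}]\times\supp\chi_0$, with $\|Q_n\|_{C^j}\le C_jd_n^{1/2}$. The solution $U_n$ generated by $\e P^1+Q_0+\dots+Q_{n-1}$ satisfies $[U_n(t_n)]_{r_n,Y_1}\le d_n$. The smallness assumption on the pressure holds at each step, because the partial sums are $O(\e^{1/2})$.

The series $\bar P^\e:=\e P^1+\sum_nQ_n$ converges in $C^\infty$, and it is $O(\e^{1/2})$ in every $C^j$. Let $\bar U^\e$ be the smooth solution that it generates. By uniqueness $\bar U^\e=U_n$ on $[0,t_n]$. For $n=0$ this gives $(iii)$. As $n\to\infty$ it gives $\bar U^\e(t_\infty)=0$, and $(i)$ follows, again by uniqueness. Lemma \ref{lem:Cauchy} and the equation give $(ii)$. \qed

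\subsection{Proof of Theorem \ref{thm:1}}

Take $(\bar U,\bar P)$ from Theorem \ref{thm:3}, with $\e$ so small that
\[
|\bar U|_s+\sup_t\|\bar P\|_{H^{s+1/2}}\le\tfrac14\min\{\e_*,\delta_*\}.
\]
Section \ref{sec:con} applies to $\bar U$. On a small ball of $E_{2m}$ define
\[
\Phi(W,f):=\big(\pa_tW-\mF(\bar U+W)+\mF(\bar U)-(0,\chi_1f),\ W(0),\ W(T)\big).
\]
We apply Theorem \ref{thm:NM} with $a_1=2m$, $\alpha=s-6>2a_1$ and $a_2=2\alpha$. Assumption \eqref{NM1} follows from \eqref{F2}. Assumption \eqref{NM2} is Theorem \ref{thm:inv} with $a_*=a_2$, because $N_{a+6}\lesssim1+\|(W,f)\|_{E_{a+m}}$ and $m\le\alpha$. Hence, for small data, there is $(W,f)\in E_{s-6}$ with
\[
\Phi(W,f)=(0,U_{in},U_{end}),\qquad\|(W,f)\|_{E_{s-6}}\le C\big(\|U_{in}\|_s+\|U_{end}\|_s\big),
\]
where $C$ depends on $\bar U$. Since $\bar U(0)=\bar U(T)=0$, the functions $U:=\bar U+W$ and $P:=\bar P+\chi_1f$ solve the control problem. We decrease $\delta$ so that $C\delta\le\frac14\min\{\e_*,\delta_*\}$. Then the required bound holds, and the solution is unique by Lemma \ref{lem:Cauchy}$(ii)$. \qed

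\subsection{Proof of Theorem \ref{thm:2}}

Take a smooth real function $v(x_2)\not\equiv0$ that vanishes on $\om$. For $n\ge1$ let $(\zeta_n,u_n)$ solve $\pa_tw=\mL w$ with $\zeta_n(0)=v(x_2)\cos(nx_1)$ and $u_n(0)=0$. Then $\zeta_n(t)=\cos(t\Om)\zeta_n(0)$.

The function $\Om_{(n,l)}$, $l\in\R$, is a symbol of order $3/2$, even in $l$. Hence $|\pa_l\Om|\lesssim|l|n^{-1/2}$ and $|\pa_l^j\Om|\lesssim n^{3/2-j}$ for $j\ge2$. It follows that
\[
|\pa_l^j\cos(t\Om_{(n,l)})|\le C_j(1+|l|)^jn^{-j/4},\qquad0\le t\le T .
\]
By Taylor's formula in $l$, for every $j$ the function $\zeta_n(t)$ equals $\cos(nx_1)$ times a differential operator applied to $v$, up to $O(n^{-j/4})$ in $L^2$. Therefore $\e_n:=\|\zeta_n\|_{L^2((0,T)\times\om)}$ decays faster than any power of $n$.

Solutions of $\pa_tU=\mL U+(0,P)$ satisfy
\begin{equation}\label{dual}
\frac d{dt}\big(\la\psi,\zeta_n\ra-\la\eta,u_n\ra\big)=\la P,\zeta_n\ra .
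\end{equation}
If $U(T)=0$, then $|\la\psi(0),\zeta_n(0)\ra|\le\e_n\|P\|_{L^2}$ for all $n$. The functions $\zeta_n(0)$ are orthogonal and have equal norms. So this fails for the smooth datum $\eta(0)=0$, $\psi(0)=\sum_n(\e_n^{1/2}+e^{-n})\zeta_n(0)$, which proves $(i)$.

Suppose that $s,s',C$ as in $(ii)$ exist. Take $U_{in}=\lambda(0,\zeta_n(0))$, with $n$ fixed and $\lambda\to0$. By Lemma \ref{lem:Cauchy} the controlled solution is $O(\lambda)$ in $X^s$, so that \eqref{dual} holds up to $O(\lambda^2)$. Dividing by $\lambda$ we find $\|\zeta_n(0)\|_{L^2}^2\lesssim n^{s'+1/2}\e_n$. This is false for large $n$. \qed

\section{Appendix A. Well-posedness of linear operators}\label{sec:WP}

Let $U$ be admissible, and let $m_0$ be the number fixed in Appendix C. For $s\ge0$ put
\begin{equation}\label{beta}
\beta_s(t):=1+\|(\pa_t\eta,V,a)(t)\|_{H^{s+m_0}} .
\end{equation}
By the estimates of Appendix C, if $m$ is large enough then $\int_0^T\beta_s+\sup_t\|\eta\|_{H^{s+m_0}}\lesssim N_s$. The number $m$ is increased a fixed finite number of times, for example by $3$ at each of the two uses of Lemma \ref{lem:int}. We write
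\[
\mP_\mu w=(\pa_t+V\cdot\nabla+\mD+\mR)w+\mu(0,\chi^2u),
\]
where $\mD w:=(-\fG u,\fL\zeta)$ and $\mR w:=((\dv V)\zeta+\Pi_0u,\ a\zeta-\Pi_0\zeta)$. As in \cite{ABH}, we estimate higher norms by an elliptic operator that commutes with the leading part. We take
\[
\mA:=-\mD^2,\qquad\mA w=(\fG\fL\zeta,\ \fL\fG u).
\]

\begin{lemma}\label{lem:en}
Let $w$ be smooth in $x$, with $\mP_\mu w=f$. The following bounds hold with constants independent of $\mu$.

$(i)$ For $t\le t'$,
\begin{equation}\label{energy}
\|w(t')\|_0^2+\mu\int_t^{t'}\|\chi u\|^2_{H^{1/2}}\lesssim\Big(\|w(t)\|_0+\int_t^{t'}\|f\|_0\Big)^2+\mu\sup_{[t,t']}\|w\|_{-1/2}^2 .
\end{equation}

$(ii)$ For every integer $k\ge1$, $w_k:=\mA^kw$ solves $\mP_\mu w_k=\mA^kf+f_k$, where
\[
\|f_k\|_0\lesssim\beta_0\|w\|_{3k}+(\beta_0N_{3k}+\beta_{3k})\|w\|_0+\mu\big(\|w\|_{3k-1}+N_{3k}\|w\|_0\big).
\]
Moreover $\|w_k\|_s\lesssim\|w\|_{3k+s}+N_{3k}\|w\|_0$ for $s\in\{-\frac12,0\}$, and $\|w\|_{3k}\lesssim\|w_k\|_0+N_{3k}\|w\|_0$.
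\end{lemma}

\begin{proof}
$(i)$ The energy $\mathcal E:=\la\fL\zeta,\zeta\ra+\la\fG u,u\ra$ is equivalent to $\|w\|_0^2$, and $\mD$ is skew-symmetric for it. One has
\[
2\la\fG u,V\cdot\nabla u\ra=\la[\fG,V\cdot\nabla]u,u\ra-\la(\dv V)\fG u,u\ra,
\]
and similarly for $\fL$. By Lemma \ref{lem:ord}, these terms and those coming from $\pa_t\fG$, $\pa_t\fL$ and $\mR$ are $O(\beta_0\mathcal E)$. Also $\la\fG u,\chi^2u\ra=\la\fG\chi u,\chi u\ra+O(\|u\|_{L^2}^2)$. Hence
\[
\mathcal E'+c\mu\|\chi u\|_{H^{1/2}}^2\le C\big(\beta_0\mathcal E+\|f\|_0\,\mathcal E^{1/2}+\mu\|u\|_{L^2}^2\big),
\]
and Gronwall's lemma applies.

$(ii)$ The operator $\mA^k$ commutes with $\mD$, and $\mR$ has order $0$ on the scale $X^s$. The commutators of $\mA^k$ with $\pa_t$, $V\cdot\nabla$ and $\chi^2$ are sums of products in which one factor $\fG$ or $\fL$ is replaced by its commutator. By Lemma \ref{lem:ord}, the order of that factor is unchanged in the first two cases and drops by one in the third. Apply \eqref{comp} with $c=(\eta,\chi,(\pa_t\eta,V,a)/\beta_0)$, using that the terms are linear in $(\pa_t\eta,V,a)$. The last two inequalities are \eqref{comp} and \eqref{ellk}.
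\end{proof}

\begin{lemma}\label{lem:WP}
For every $\mu\ge0$ the operator $\mP_\mu$ has a propagator $S_\mu(t,t')$, defined for all $t,t'\in[0,T]$ and strongly continuous on $X^s$ for $s\ge0$. For integers $k\ge0$ and real $s\ge3$,
\[
\|S_\mu v\|_{3k}\le C_{k,\mu}\big(\|v\|_{3k}+N_{3k}\|v\|_0\big),\qquad\|S_\mu v\|_s\le C_{s,\mu}\big(\|v\|_s+N_s\|v\|_3\big).
\]
Sources in $L^1X^s$ are treated by Duhamel's formula. If $\bar S_0$ corresponds to another admissible path $\bar U$, then $\|(S_0-\bar S_0)v\|_3\lesssim|U-\bar U|_{2m}\|v\|_6$.
\end{lemma}

\begin{proof}
For fixed $\mu$ the damping is a bounded term, which we include in $\mR$. The energy estimate then holds in both time directions. Applied to $w$ and $w_k$, it gives the a priori bound at the levels $3k$.

For existence, replace $\mD$ by $\mD(1+\e\mA)^{-1}$. Since $\mA$ is elliptic and positive for $\mathcal E$, this operator is bounded on each $X^s$. The new system is a transport equation with a bounded perturbation, so it is solvable. The regularized operator is still skew-symmetric for $\mathcal E$ and commutes with $\mA$. Thus the bounds are uniform in $\e$, and we let $\e\to0$ by compactness.

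Real indices follow from Lemma \ref{lem:int}, and continuity follows by density. Finally, $(S_0-\bar S_0)v$ solves $\mP_0w=(\bar\mP_0-\mP_0)\bar S_0v$ with zero datum, and the source is $O(|U-\bar U|_{2m}\|v\|_6)$ in $L^1X^3$.
\end{proof}

\section{Appendix B. Nash-Moser theorem}\label{sec:NM}

On the scales \eqref{EF} we use the smoothing operators $\Pi_{2^j}$ and the associated dyadic blocks $R_j$. They satisfy the usual smoothing inequalities. Moreover $\|u\|_{E_a}^2\lesssim\sum_j\|R_ju\|_{E_a}^2$ and $\|\bg\|_{F_a}^2=\sum_j\|R_j\bg\|_{F_a}^2$. The same is true if the components $f$ and $H_{end}$ are omitted. For these scales, Theorem 2.1 of \cite{BH}, with $\beta=\alpha$ and $a_0=\mu=a_1$ in the notation of that paper, reads as follows.

\begin{theorem}[Baldi-Haus]\label{thm:NM}
Let $a_1>0$, $\alpha>2a_1$ and $a_2>2\alpha-a_1$. Let $\mathcal V$ be a convex neighbourhood of $0$ in $E_{a_1}$. Assume that $\Phi:\mathcal V\cap E_{a+a_1}\to F_a$ is $C^2$ for $0\le a\le a_2-a_1$, with
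\begin{equation}\label{NM1}
\|\Phi''(u)[v,w]\|_a\lesssim\|v\|_{a+a_1}\|w\|_{a_1}+\|v\|_{a_1}\|w\|_{a+a_1}+(1+\|u\|_{a+a_1})\|v\|_{a_1}\|w\|_{a_1},
\end{equation}
where the norms are those of $E_a,F_a$. Assume that, for $u\in\bigcap_aE_a$ small in $E_{a_1}$, $\Phi'(u)$ has a right inverse $\Psi(u):\bigcap_aF_a\to E_{a_2}$ with
\begin{equation}\label{NM2}
\|\Psi(u)\bg\|_a\lesssim\|\bg\|_a+(1+\|u\|_{a+\alpha})\|\bg\|_0,\qquad a_1\le a\le a_2 .
\end{equation}
Then for every sufficiently small $\bg\in F_\alpha$ there is $u\in E_\alpha$ with $\Phi(u)=\Phi(0)+\bg$ and $\|u\|_\alpha\lesssim\|\bg\|_\alpha$. If the assumptions also hold with $a_2+c$ in place of $a_2$, and $\bg\in F_{\alpha+c}$, then $u\in E_{\alpha+c}$.
\end{theorem}

The Cauchy theory for \eqref{WW} is well known (see \cite{ABZ}). We derive it in the form that we use.

\begin{lemma}[Cauchy problem]\label{lem:Cauchy}
$(i)$ Let $s\ge s_0$ and $U_{in}\in X_0^s$. If $d:=\|U_{in}\|_s+\|P\|_{L^2H^{s+1/2}}$ is small enough, then \eqref{eq} has a solution on $[0,T]$ with $U(0)=U_{in}$ and $|U|_s\lesssim d$. It is smooth if $U_{in}$ and $P$ are smooth.

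$(ii)$ Let $U$ be a solution in $C([0,T],X_0^{s_0})$ with $|U|_{2m}\le\delta_*$. On any subinterval, $U$ is the only solution that is continuous with values in $X^{s_0}_0$ and has the same pressure and initial value.
\end{lemma}

\begin{proof}
$(i)$ Apply Theorem \ref{thm:NM} to $\Phi(U):=(\pa_tU-\mF(U),U(0))$, with $a_1=2m$ and $\alpha=s-6$. By \eqref{F2}, \eqref{conj} and Lemma \ref{lem:WP}, the assumptions hold for every $a_2$, on a ball that does not depend on $a_2$. This gives existence and smoothness in $x$. Smoothness in $t$ follows from the equation.

$(ii)$ As long as it is small, the difference $H$ of two solutions satisfies $\pa_tH-\mF'(U)H=R$, where
\[
\|R\|_0\lesssim\|H\|_m^2\lesssim\|H\|_0\|H\|_{2m}
\]
by \eqref{F2}. The energy estimate \eqref{energy} needs only the regularity available here. With Gronwall's lemma it gives $H=0$.
\end{proof}

\section{Appendix C. Tame estimates}\label{sec:tame}

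Tame estimates for $G(\eta)$ go back to Lannes \cite{La}. We give short proofs of the periodic versions that we need. Functions on $\T^2$ may take values in a Hilbert space. Let $c$ be a finite list of smooth coefficients, including $\eta$, with $\|\eta\|_{H^3}$ below a fixed small constant; this determines $\delta_*$.

We say that a family of linear operators $A(c)$ \emph{has order $r$} if two conditions hold. First, it commutes with the simultaneous translations of $c$ and of its argument. Second, for some $s\in\R$ and some $m_0$, the map $c\mapsto A(c)$ is smooth from $H^{m_0}$ to the bounded operators $H^{s+r}\to H^s$, with each derivative bounded on bounded sets.

The first condition gives Leibniz' rule
\begin{equation}\label{leib}
\pa_j(A(c)u)=A(c)\pa_ju+A'(c)[\pa_jc]u .
\end{equation}
By \eqref{leib} the second condition passes from $s$ to $s+1$, if $m_0$ is increased. It also passes to $s-1$, by writing $u=u_0+\sum\pa_ju_j$ with $u_j\in H^{s+r}$. By interpolation it holds for every $s$, with $m_0$ depending on $s$. Consequently orders add under composition, and adjoints and derivatives $A'(c)[c']$ have the same order as $A$. If $A(c):H^{s+r}\to H^s$ is uniformly invertible for one $s$, its inverse has order $-r$.

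We use the following consequence of the log-convexity of Sobolev norms. If $\|c\|_{H^{m_0}}\lesssim1$, $\alpha>0$, $\beta\ge0$, $r\in\R$ and $\e>0$, then
\begin{equation}\label{inter}
\|c\|_{H^{m_0+\alpha}}\|u\|_{H^{r+\beta}}\le\e\|u\|_{H^{r+\alpha+\beta}}+C_\e\|c\|_{H^{m_0+\alpha+\beta}}\|u\|_{H^r}.
\end{equation}

\begin{lemma}\label{lem:tame}
Let $A$ have order $r$. There is $m_0$ such that, for $\|c\|_{H^{m_0}}\lesssim1$ and all $s\ge0$,
\[
\|A(c)u\|_{H^s}\lesssim\|u\|_{H^{s+r}}+\|c\|_{H^{s+m_0}}\|u\|_{H^r}.
\]
If $r\ge0$ and $\lceil u\rceil_s:=\|u\|_{H^s}+\|c\|_{H^{s+m_0}}\|u\|_{L^2}$, then
\begin{equation}\label{comp}
\lceil A(c)u\rceil_s\lesssim\lceil u\rceil_{s+r}.
\end{equation}
Thus \eqref{comp} holds, with the same $m_0$, for products of any length of finitely many such families.
\end{lemma}

\begin{proof}
Choose $m_0$ suitable for all indices in $[0,1]$. Write $s=n+s'$, with $n$ an integer and $s'\in[0,1)$. By \eqref{leib}, a derivative of order at most $n$ of $A(c)u$ is a sum of terms $A^{(j)}(c)[\pa^{\alpha_1}c,\dots,\pa^{\alpha_j}c]\pa^\beta u$, with $\sum|\alpha_i|+|\beta|\le n$. Their $H^{s'}$ norms are bounded by
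\[
C\prod_i\|c\|_{H^{m_0+|\alpha_i|}}\,\|u\|_{H^{r+s'+|\beta|}}\lesssim\big(1+\|c\|_{H^{m_0+n-|\beta|}}\big)\|u\|_{H^{r+s'+|\beta|}}.
\]
Both assertions now follow from \eqref{inter}.
\end{proof}

We flatten the fluid domain by $y=z+(1+z/h)\eta(x)$, $z\in(-h,0)$, where $z/h:=0$ if $h=\infty$. The Dirichlet integral becomes $\int(1+\Sigma)\nabla\Phi\cdot\nabla\Phi$, where now $\nabla=\nabla_{x,z}$. The symmetric matrix $\Sigma$ is an analytic function of $(\eta,\nabla_x\eta)$, uniformly in $z$, and it vanishes at zero.

Let $Eu$ be the gradient of the harmonic extension of $u$ to the flat strip. The operator $E$ is bounded from $H^{s+1/2}$ to $L^2_zH^s_x$. Let $\Pi$ be the $L^2$-orthogonal projection onto the gradients of functions that vanish at $z=0$. It commutes with translations, so it is a contraction of every $L_z^2H^s_x$. The flattened potential $\Phi_u$ with trace $u$ satisfies $\nabla\Phi_u=Eu-\Pi\Sigma\nabla\Phi_u$. Therefore
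\begin{equation}\label{DN}
\nabla\Phi_u=(1+\Pi\Sigma)^{-1}Eu,\qquad G(\eta)=E^*(1+\Sigma)(1+\Pi\Sigma)^{-1}E .
\end{equation}

\begin{lemma}\label{lem:an}
For $s\ge1$, $\mF$ is analytic from a ball centred at $0$ in $X^{s+3/2}$ to $X^s$.
\end{lemma}

\begin{proof}
If $\eta\in H^{s+5/2}$ is small, then $\Sigma$ is a small multiplier of $L^2_zH_x^{s+3/2}$ that depends analytically on $\eta$. By the Neumann series in \eqref{DN}, $G(\eta):H^{s+2}\to H^{s+1}$ is analytic in $\eta$. For the other terms use that $H^{s+1/2}$ and $H^{s+3/2}$ are algebras.
\end{proof}

\begin{lemma}\label{lem:ord}
The families $\fG^{\pm1}$ and $\fL^{\pm1}$ have orders $\pm1$ and $\pm2$. For a function $v$, regarded as a coefficient, $[\fG,v]$ and $[\fL,v]$ have orders $0$ and $1$. For a vector field $V$, $[\fG,V\cdot\nabla_x]$ and $[\fL,V\cdot\nabla_x]$ have orders $1$ and $2$.
\end{lemma}

\begin{proof}
For $\fL$ and its commutators this is clear. By \eqref{DN}, $u\mapsto\nabla\Phi_u$ has order $1/2$, with values in $L^2_z$, and $G$ has order $1$. The operators $\fG$ and $\fL$ are uniformly coercive on $H^{1/2}$ and $H^1$, which gives the inverses.

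Let $\vartheta(z)$ be a compactly supported cutoff with $\vartheta(0)=1$, and let $\tilde v:=\vartheta v$. The map $u\mapsto\Phi_u|_{\supp\vartheta}$ sends $H^{1/2}$ to $L^2_zH^1_x$, so it has order $-1/2$. Use $\tilde v\Phi_u$ and $\tilde v\Phi_{u'}$ as extensions of $vu$ and $vu'$ in the variational formula for $G$. This gives
\[
\la[G,v]u,u'\ra=\int(1+\Sigma)\nabla\tilde v\cdot(\Phi_u\nabla\Phi_{u'}-\Phi_{u'}\nabla\Phi_u),
\]
so that $[G,v]$ has order $0$. Finally, by \eqref{leib}, $[G,V\cdot\nabla_x]=\sum_j\big([G,V_j]\pa_j-V_jG'(\eta)[\pa_j\eta]\big)$.
\end{proof}

We fix $m_0$ large enough for these finitely many families. Lemma \ref{lem:tame}, applied to $\mA^{-1}$, gives $\|w\|_{s+3}\lesssim\|\mA w\|_s+\|\eta\|_{H^{s+3+m_0}}\|w\|_0$ for $s\ge0$. Iterating,
\[
\|w\|_{3k}\lesssim\|\mA^kw\|_0+\sum_{j<k}\|\eta\|_{H^{3(k-j)+m_0}}\|\mA^jw\|_0 .
\]
By \eqref{comp}, and by \eqref{inter} with small $\e$, this implies
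\begin{equation}\label{ellk}
\|w\|_{3k}\lesssim\|\mA^kw\|_0+\|\eta\|_{H^{3k+m_0}}\|w\|_0 .
\end{equation}
Apply Lemma \ref{lem:tame} to $G$ and its derivatives, with the increments normalized in $H^{m_0}$, and use the classical estimates for products and compositions. It follows that, for $m$ large and all $s\ge0$, $\mF$ is smooth from $\{U\in X^{s+m}:\|U\|_m<2\delta_*\}$ to $X^s$, and
\begin{equation}\label{F2}
\|\mF''(U)[H_1,H_2]\|_s\lesssim\|H_1\|_{s+m}\|H_2\|_m+\|H_1\|_m\|H_2\|_{s+m}+\|U\|_{s+m}\|H_1\|_m\|H_2\|_m .
\end{equation}

\begin{lemma}[Interpolation of tame estimates]\label{lem:int}
Let $A$ be a linear operator and $N\ge0$. If $\|Aw\|_s\le\|w\|_s+N\|w\|_q$ for $s=s_1$ and $s=s_1+3$, then $\|Aw\|_s\le2(\|w\|_s+N\|w\|_{q+3})$ for all $s\in[s_1,s_1+3]$.
\end{lemma}

\begin{proof}
Let $W$ be the Fourier multiplier $1+N(1+|k|^2)^{(q-s_1)/2}$. For $s=s_1$ and $s=s_1+3$ the assumption gives $\|Aw\|_s\le2\|Ww\|_s$. By interpolation $AW^{-1}$ has norm at most $2$ at all intermediate indices, where $\|Ww\|_s\le\|w\|_s+N\|w\|_{q+3}$.
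\end{proof}

\begin{thebibliography}{99}
\begin{small}
\bibitem{Al} T. Alazard, \emph{Stabilization of the water-wave equations with surface tension}. Ann. PDE 3 (2017).
\bibitem{ABH} T. Alazard, P. Baldi, D. Han-Kwan, \emph{Control of water waves}. J. Eur. Math. Soc. 20 (2018), 657--745.
\bibitem{ABZ} T. Alazard, N. Burq, C. Zuily, \emph{On the water-wave equations with surface tension}. Duke Math. J. 158 (2011).
\bibitem{AM} T. Alazard, G. M\'etivier, \emph{Paralinearization of the Dirichlet to Neumann operator, and regularity of three-dimensional water waves}. Comm. PDE 34 (2009).
\bibitem{BFH} P. Baldi, G. Floridia, E. Haus, \emph{Exact controllability for quasi-linear perturbations of KdV}. Anal. PDE 10 (2017); arXiv:1510.07538.
\bibitem{BH} P. Baldi, E. Haus, \emph{A Nash-Moser-H\"ormander implicit function theorem with applications to control and Cauchy problems for PDEs}. J. Funct. Anal. 273 (2017); arXiv:1609.00213.
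\bibitem{BHM} P. Baldi, E. Haus, R. Montalto, \emph{Controllability of quasi-linear Hamiltonian NLS equations}. J. Differential Equations 264 (2018).
\bibitem{BLR} C. Bardos, G. Lebeau, J. Rauch, \emph{Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary}. SIAM J. Control Optim. 30 (1992).
\bibitem{Be} K. Beauchard, \emph{Local controllability of a 1-D Schr\"odinger equation}. J. Math. Pures Appl. 84 (2005).
\bibitem{Co} J.-M. Coron, \emph{Control and nonlinearity}. Amer. Math. Soc., 2007.
\bibitem{CGW} J.-M. Coron, O. Glass, Z. Wang, \emph{Exact boundary controllability for 1-D quasilinear hyperbolic systems with a vanishing characteristic speed}. SIAM J. Control Optim. 48 (2009/10).
\bibitem{DZ} Q. Ding, J.-C. Zhao, \emph{Stabilization of gravity-capillary water waves with constant vorticity}. arXiv:2611.02570.
\bibitem{Doi} S. Doi, \emph{Smoothing effects of Schr\"odinger evolution groups on Riemannian manifolds}. Duke Math. J. 82 (1996).
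\bibitem{HP} E. Haus, S. Pasquali, \emph{Controllability for 2D water waves: effects of bottom topography and constant vorticity}. arXiv:2609.09014.
\bibitem{IN} F. Iandoli, J. Niu, \emph{Controllability of quasi-linear Hamiltonian Schr\"odinger equations on tori}. J. Differential Equations 390 (2024).
\bibitem{Ja} S. Jaffard, \emph{Contr\^ole interne exact des vibrations d'une plaque rectangulaire}. Portugal. Math. 47 (1990).
\bibitem{JL} D. Jerison, G. Lebeau, \emph{Nodal sets of sums of eigenfunctions}. In: Harmonic analysis and partial differential equations, Univ. Chicago Press, 1999.
\bibitem{La} D. Lannes, \emph{Well-posedness of the water-waves equations}. J. Amer. Math. Soc. 18 (2005).
\bibitem{LR} G. Lebeau, L. Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}. Comm. PDE 20 (1995).
\bibitem{LU} J. Lee, G. Uhlmann, \emph{Determining anisotropic real-analytic conductivities by boundary measurements}. Comm. Pure Appl. Math. 42 (1989).
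\bibitem{MR} F. Maci\`a, G. Rivi\`ere, \emph{Concentration and non-concentration for the Schr\"odinger evolution on Zoll manifolds}. Comm. Math. Phys. 345 (2016).
\bibitem{Ma} F. Marbach, \emph{Time-iteration methods for controllability}. arXiv:2602.19272.
\bibitem{MRR} P. Martin, L. Rosier, P. Rouchon, \emph{Null controllability of the heat equation using flatness}. Automatica 50 (2014).
\bibitem{RT} F. Rousset, N. Tzvetkov, \emph{Transverse instability of the line solitary water-waves}. Invent. Math. 184 (2011).
\bibitem{Ru} D. L. Russell, \emph{Controllability and stabilizability theory for linear partial differential equations: recent progress and open questions}. SIAM Rev. 20 (1978).
\bibitem{WY} L. Wan, J. Yang, \emph{Exact controllability of two-dimensional hydroelastic waves}. arXiv:2603.01646.
\bibitem{Zhu} H. Zhu, \emph{Control of three dimensional water waves}. Arch. Ration. Mech. Anal. 236 (2020); arXiv:1712.06130.
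\end{small}
\end{thebibliography}

\end{document}
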